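\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\hr}{\widehat{r}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Regular multiplicative unitaries have antipodes and Haar weights}
\author{Claude}
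\date{Autonomous unpublished manuscript}
\keywords{Multiplicative unitary, regularity, antipode, Haar weight, braided quantum groups}
\subjclass[2020]{Primary: 46L67, Secondary: 46L89, 22D35, 47B07}

\begin{abstract}
We prove that every regular multiplicative unitary in the sense of Baaj and Skandalis comes from a locally compact quantum group in the sense of Kustermans and Vaes. Nothing is assumed about the antipode. We show that regularity forces it to be closable, and then we construct the unitary antipode and the Haar weights. In particular every Kac system has Haar weights, and every regular multiplicative unitary is biregular and has a modular amplification. The proof is based on the spectral theory of compact operators. As an application, the bosonization of a regular braided multiplicative unitary over an abelian group is a locally compact quantum group.
\end{abstract}

\maketitle

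\section{Introduction}
There are three established ways of introducing quantum groups in operator algebras. Baaj and Skandalis \cite{BS} start from a multiplicative unitary, i.e.\ a unitary $V\in\B(H\otimes H)$ with
\[V_{12}V_{13}V_{23}=V_{23}V_{12}.\]
They assume that $V$ is \emph{regular}, which means that
\[\mathcal{C}(V)=\{(\id\otimes\omega)(\Sigma V):\omega\in\B(H)_*\}\]
is a dense subspace of the compact operators ($\Sigma$ is the flip). Woronowicz \cite{W} and So\l tan and Woronowicz \cite{SW1,SW2} replace regularity by manageability or modularity. These conditions postulate positive operators which encode the polar decomposition of the antipode. Finally Kustermans and Vaes \cite{KV1,KV2} (see also \cite{MNW}) postulate the Haar weights.

The third approach implies the second. The position of the first one, which is the oldest, has remained unclear. A regular multiplicative unitary gives two $\mathrm{C}^*$-bialgebras in duality and a densely defined antipode
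\begin{equation}\label{antipode}
(\nu\otimes\id)(V)\longmapsto(\nu\otimes\id)(V^*).
\end{equation}
In \cite{BS} the Haar measure is obtained when $V$ is commutative or of compact or discrete type. To our knowledge, for general regular $V$ it was not known whether \eqref{antipode} is closable, let alone whether Haar weights exist, even for the Kac systems of \cite{BS}. Later treatments add data which implement the antipode, such as the positive operators of \cite{W,SW1} or the antilinear operators of \cite{MVD}. Haar weights were then found for particular classes of examples, see e.g.\ \cite{VD1}. The problem of deriving them from properties of a multiplicative unitary is discussed in \cite[Section 5.5]{VD3}.

In this paper we show that regularity alone is enough: \emph{every regular multiplicative unitary defines a locally compact quantum group in the sense of Kustermans and Vaes, and is quasi-equivalent to its right regular representation} (Theorem \ref{main}). Thus the quantum groups of Baaj and Skandalis are exactly the regular locally compact quantum groups with separable predual. It follows that a regular multiplicative unitary is biregular and becomes modular after amplification (Corollary \ref{modular}).

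The main difficulty is the closability of the antipode. Regularity says that certain subspaces are dense. Closability says that two dense subspaces, the slices of $V$ and the slices of $V^*$, have a large intersection, and at the outset not one non-zero element of this intersection is available. We find such elements as eigenvectors. If an operator is compact on a Banach space and also on a densely embedded Banach space, then its eigenvectors for non-zero eigenvalues lie in the smaller space. In Section \ref{reg} we turn regularity into a source of compact maps. In Section \ref{clos}, after adding an auxiliary leg, we construct maps which are compact on both subspaces at once. This gives closability, and the unitary antipode follows in Section \ref{uan}. In Section \ref{haar} we use the same principle again to compare two representations of the Heisenberg algebra of $V$, one on a von Neumann algebra and one on a Hilbert space. We get a closed intertwiner between them, and this is the GNS map of the Haar weight.

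Several ingredients are borrowed. Comparing eigenvectors in nested spaces is a classical device, cf.\ \cite{Lax}. The positive eigenfunctional in Section \ref{haar} comes from the argument of Krein and Rutman \cite{KR}. Obtaining the integral from a comparison of Hopf modules is the idea of Larson and Sweedler \cite{LS} in finite dimensions. The polar decomposition in Section \ref{uan} follows the pattern of \cite{KV1,VD2}, where the closed involutions are built from Haar weights. The description of weights by closed GNS maps is used in \cite{MNW}.

Our motivation came from the work of Kasprzak \cite{Kasp}. He applies Rieffel deformation to quantum groups given by modular multiplicative unitaries, obtains braided quantum groups, and points out that their analytic theory is incomplete. The theory developed since then \cite{MRW,Roy} rests on manageability, while regular braided multiplicative unitaries were introduced by Buecher and Roy \cite{BR}. In Section \ref{br} we consider braidings given by a bicharacter of an abelian group. We show that in this case regularity suffices for the bosonization to be a locally compact quantum group.

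Let us fix the notation. Multiplicative unitaries act on separable Hilbert spaces, and $\K=\K(H)$ denotes the compact operators. Scalar products are linear in the second variable. A vector $\xi\in H$ is viewed as an operator $\mathbb{C}\to H$, and we put $H^*=\{\xi^*:\xi\in H\}$ and $\omega_{\xi,\eta}(x)=\xi^*x\eta$. For a functional $\omega$ we write $\bar\omega(x)=\overline{\omega(x^*)}$. The spatial and the von Neumann tensor products are denoted by $\otimes$ and $\vt$. Leg numbering is used also for vectors and functionals, so that $\omega_5(\,\cdot\,)$ is the slice with $\omega$ in the fifth leg. The closed linear span of a set $X$ is $[X]$. For a set of completely bounded maps the closure is taken in the norm $\|\cdot\|_{\cb}$.

\section{Regular multiplicative unitaries and compact maps}\label{reg}
Until the end of Section \ref{haar}, $V\in\B(H\otimes H)$ is a regular multiplicative unitary. We put
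\[
\rho(\omega)=(\id\otimes\omega)(V),\quad \lambda(\nu)=(\nu\otimes\id)(V^*),\quad
\Delta(x)=V(x\otimes1)V^*,\quad \hD(y)=V^*(1\otimes y)V.
\]
The pentagon equation reads $(\id\otimes\Delta)(V)=V_{12}V_{13}$ or $(\hD\otimes\id)(V)=V_{13}V_{23}$. We use the following results of \cite[Section 3]{BS}.
\begin{itemize}
\item $A=[\lambda(\B(H)_*)]$ and $\hA=[\rho(\B(H)_*)]$ are non-degenerate $\mathrm{C}^*$-subalgebras of $\B(H)$.
\item $V$ is a multiplier of $\hA\otimes A$ and $[(\hA\otimes1)V(1\otimes A)]=\hA\otimes A$.
\item $[\Delta(A)(1\otimes A)]=[\Delta(A)(A\otimes 1)]=A\otimes A$, and similarly for $(\hA,\hD)$.
\item $\widehat V=\Sigma V^*\Sigma$ is a regular multiplicative unitary.
\end{itemize}
Passing from $V$ to $\widehat V$ exchanges $A$ with $\hA$ and $\rho$ with $\lambda$. By non-degeneracy we get
\begin{align}
V(X\otimes Y)=V^*(X\otimes Y)&=X\otimes Y, && X\in\{\hA,\K,H\},\ Y\in\{A,\K,H\},\label{mult}\\
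[(X\otimes1)V(1\otimes Y)]&=X\otimes Y, && X\in\{\hA,\K,H^*\},\ Y\in\{A,\K,H\},\label{regu}
\end{align}
and, for $Y\in\{\K,H\}$,
\begin{equation}\label{canc}
[\Delta(A)(1\otimes Y)]=A\otimes Y,\quad [\hD(\hA)(1\otimes Y)]=\hA\otimes Y,\quad [\hD(\hA)(Y\otimes1)]=Y\otimes\hA.
\end{equation}
We refer to the adjoints of these equalities by the same numbers.

Let $M=A''$ and $\hM=\hA''$. We view $\rho:M_*\to\hA$ and $\lambda:\hM_*\to A$ as injective maps with dense ranges. For $\omega\in M_*$ and $\nu\in\hM_*$ we define the convolution operators
\[\ell_\omega=(\omega\otimes\id)\Delta,\qquad r_\omega=(\id\otimes\omega)\Delta,\qquad \hr_\nu=(\id\otimes\nu)\hD.\]
The first two act on $M$ and the third on $\hM$. For a von Neumann algebra $N$ and a $\mathrm{C}^*$-subalgebra $B\subset N$ we put
\[\FF(N,B)=[\,x\mapsto\mu(x)b:\mu\in N_*,\ b\in B\,].\]
The elements of $\FF(N,B)$ are normal compact maps on $N$ with range in $B$.

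The following observation will be used many times. If a map depends linearly and continuously on an operator occurring in its formula, then this operator may be replaced by the members of any family with the same closed span, without changing the closed span of the maps. Inside the brackets all parameters run independently over their natural ranges. In particular $a\in A$, $w\in\hA$ and $k,k'\in\K$.

\begin{lemma}\label{compact}
We have $[x\mapsto\ell_\omega(x)a]=\FF(M,A)$ and
\[[y\mapsto\hr_\nu(y)w]=[y\mapsto w\,\hr_\nu(y)]=[y\mapsto\hr_\nu(yw)]=\FF(\hM,\hA).\]
\end{lemma}
\begin{proof}
For $\omega=\omega_{\xi,\eta}$ we have $\ell_\omega(x)a=(\xi^*\otimes1)V(x\otimes1)V^*(\eta\otimes a)$. Using \eqref{mult} and then \eqref{regu} we obtain
\[[x\mapsto\ell_\omega(x)a]=[x\mapsto(\xi^*\otimes1)V(1\otimes a)(x\eta\otimes1)]=[x\mapsto(\xi^*x\eta)\,a].\]
The same statement for $\widehat V$ is $[y\mapsto\hr_\nu(y)w]=\FF(\hM,\hA)$. Taking adjoints moves $w$ to the left. Finally $\hr_{\omega_{\xi,\eta}}(yw)=(1\otimes\xi^*)\hD(y)\hD(w)(1\otimes\eta)$, so $[y\mapsto\hr_\nu(yw)]=[y\mapsto\hr_\nu(y)w]$ by \eqref{canc}.
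\end{proof}

\begin{lemma}\label{riesz}
Let $X$ and $Y$ be Banach spaces.
\begin{itemize}
\item[(i)] Let $j:Y\to X$ be bounded with dense range. Let $P$ and $Q$ be compact operators on $X$ and $Y$ with $Pj=jQ$. Then every eigenvector of $P$ for a non-zero eigenvalue belongs to $j(Y)$.
\item[(ii)] Let $Q_n$ be operators on $Y$ converging in norm to an idempotent with one-dimensional range $\mathbb{C}\theta$. For large $n$, $Q_n$ has an isolated non-zero eigenvalue whose Riesz projection has rank one, and the corresponding eigenvectors $\theta_n$ can be chosen so that $\theta_n\to\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Integrating the resolvents over a small circle around the eigenvalue gives Riesz projections $p$ and $q$ with $pj=jq$. The space $pj(Y)$ is dense in the finite-dimensional space $p(X)$. Hence $p(X)=jq(Y)$.

(ii) The Riesz projections of $Q_n$ for the circle $|z-1|=\frac12$ converge in norm to the given idempotent. So they eventually have rank one, and we apply them to $\theta$.
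\end{proof}

\section{Closability of the antipode}\label{clos}
Let
\[M_*^\sharp=\{\omega\in M_*:\rho(\omega)^*\in\rho(M_*)\},\qquad \hM_*^\sharp=\{\nu\in\hM_*:\lambda(\nu)^*\in\lambda(\hM_*)\}.\]
We write $\rho(\omega)^*=\rho(\omega^\sharp)$ and $\lambda(\nu)^*=\lambda(\nu^\sharp)$. For $\omega\in M_*^\sharp$ we have $\bar\omega((\nu\otimes\id)(V^*))=\omega^\sharp((\nu\otimes\id)(V))$. Therefore \eqref{antipode} is closable as soon as $M_*^\sharp$ is dense in $M_*$, and this is what we are going to prove.

Let $N=M\vt\B(H)$ and $\widehat N=\hM\vt\B(H)$. Consider the unitary
\[U=V_{13}V_{14}\Sigma_{24}=V_{13}\Sigma_{24}V_{12}\in\widehat N\vt N,\]
where $\widehat N$ occupies the legs $1,2$ and $N$ the legs $3,4$. Define
\[j:N_*\to\widehat N,\qquad j(\theta)=(\id\otimes\theta)(U).\]
Since $j(\mu\otimes\omega_{\xi,\eta})=(\rho(\mu)\otimes\eta\xi^*)V$, the range of $j$ is a dense subspace of $\hA\otimes\K$. For a finite rank operator $k$ we have
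\begin{equation}\label{sliceU}
\Tr_2(Uk_2)=V_{13}V_{14}k_4=(\id\otimes\Delta)(V)_{134}\,k_4.
\end{equation}
By \eqref{canc}, the slices of $U$ with functionals from $\widehat N_*$ are therefore $\sigma$-weakly dense in $N$.

We call a normal completely bounded map $P$ on $\widehat N$ \emph{admissible} if there is a normal completely bounded map $Q_P$ on $N$ such that
\[(P\otimes\id)(U)=(\id\otimes Q_P)(U).\]
By the two density statements above, $P$ and $Q_P$ determine each other. Admissible maps form an algebra, and
\begin{equation}\label{adm}
Q_{PP'}=Q_{P'}Q_P,\qquad P(j(\theta))=j(\theta\circ Q_P).
\end{equation}
In particular they preserve $\hA\otimes\K$.

\begin{lemma}\label{five}
Let $k\in\B(H)$, $y\in\hM$, $\omega\in\B(H)_*$, $\nu\in\hM_*$ and $c^*=(\id\otimes\omega)(V^*\Sigma)$. The following maps are admissible:
\[
\begin{array}{lll}
\textup{(a)}& P(Z)=(1\otimes k)Z, & Q_P(F)=F(1\otimes k),\\[2pt]
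\textup{(b)}& P(Z)=Z\hD(y), & Q_P(F)=(1\otimes y)F,\\[2pt]
\textup{(c)}& P(Z)=\hD(\rho(\omega))Z, & Q_P(F)=\omega_5\big((\Delta\otimes\id)(F)_{534}V_{45}\big),\\[2pt]
\textup{(d)}& P(Z)=Z(1\otimes c^*), & Q_P(F)=\omega_5\big(V_{45}^*\Sigma_{45}(\Delta\otimes\id)(F)_{354}\big),\\[2pt]
\textup{(e)}& P(Z)=E_\nu(Z):=\nu_5\big(V_{52}(\hD\otimes\id)(Z)_{152}V_{52}^*\big), & Q_P(F)=F\,\nu_5(V_{54}V_{53}).
\end{array}
\]
\end{lemma}
\begin{proof}
Case (a) is the identity $k_2U=Uk_4$. Case (b) follows from $V_{12}\hD(y)_{12}=y_2V_{12}$. For (c) we use $\hD(\rho(\omega))_{12}=\omega_5(V_{15}V_{25})$ and
\[V_{15}V_{25}U=(V_{15}V_{13})V_{14}\Sigma_{24}V_{45}.\]
The pentagon equation gives $V_{14}V_{45}^*\Sigma_{45}=V_{45}^*\Sigma_{45}V_{15}V_{14}$. Hence
\[Uc_2^*=V_{13}V_{14}c_4^*\Sigma_{24}=\omega_5\big(V_{45}^*\Sigma_{45}(V_{13}V_{15})V_{14}\Sigma_{24}\big),\]
which is (d). Finally, applying $\hD$ to the first leg of $U$ and placing the result in the legs $1,5$ gives $V_{13}V_{53}\Sigma_{24}V_{12}V_{52}$. Conjugation by $V_{52}$ turns this into $V_{52}V_{13}V_{53}\Sigma_{24}V_{12}=UV_{54}V_{53}$, which proves (e).
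\end{proof}

For a map $P$ on $\widehat N$ put $P^\dagger(Z)=P(Z^*)^*$. Let $\mathfrak A$ be the algebra generated by the maps (a) with $k\in\mathcal{C}(V)$, the maps (b) with $y\in\rho(M_*)^*$, and all maps (c), (d), (e). The operation $\dagger$ is antilinear and multiplicative. It exchanges the generators (a) with (d), the generators (b) with (c), and $E_\nu$ with $E_{\bar\nu}$. Thus $\mathfrak A$ consists of admissible maps and $\mathfrak A^\dagger=\mathfrak A$. Consider the two-sided ideal
\[\mathfrak I=\{P\in\mathfrak A: P\text{ and }Q_P\text{ are compact}\}.\]

\begin{proposition}\label{ideal}
The closure of $\{Q_P:P\in\mathfrak I\}$ contains $\FF(N,A\otimes\K)$.
\end{proposition}
\begin{proof}
For $c,d\in\mathcal{C}(V)$ consider the element of $\mathfrak A$ given by
\begin{equation}\label{basic}
P(Z)=\hD(\rho(\omega))(1\otimes c)\,E_\nu\big(Z(1\otimes d^*)\big).
\end{equation}
We first show that $P$ is compact. By \eqref{canc} we have $\hD(\rho(\omega))(1\otimes c)\in\hA\otimes\K$. So $P$ lies in the closed span of the maps
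\[Z\mapsto w_1\,(\xi_5^*k_2V_{52})\,(\hD\otimes\id)(Z)_{152}\,(k'_2V_{52}^*\eta_5).\]
We apply \eqref{mult} to the first bracket and \eqref{regu} to the last one. This gives
\[P\in[\,Z\mapsto(w\otimes k)(\hr_\nu\otimes\id)(Z)(1\otimes k')\,]=\FF(\widehat N,\hA\otimes\K),\]
where the equality follows from Lemma \ref{compact}.

It remains to show that the maps $Q_P$, with $P$ as in \eqref{basic}, have closed span $\FF(N,A\otimes\K)$. By \eqref{adm}, $Q_P$ is obtained by applying in turn the maps (c), (a), (e), (d) from the right column of Lemma \ref{five}. After the first two, the closed span is
\[[\,F\mapsto\xi_5^*(\Delta\otimes\id)(F)_{534}\,V_{45}k_4\eta_5\,]=[\,F\mapsto(\ell_\omega\otimes\id)(F)(1\otimes k)\,]\]
by \eqref{mult}. Again by \eqref{mult}, $[k_4\xi_5^*V_{54}V_{53}\eta_5]=[k_4\xi_5^*V_{53}\eta_5]=A\otimes\K$. Hence after the third map the closed span is
\[[\,F\mapsto(\ell_\omega\otimes\id)(F)(a\otimes k)\,]=[\,F\mapsto a\otimes(\mu\otimes\id)(F)k\,],\]
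where we used Lemma \ref{compact}. The fourth map, for the functional $\omega_{\xi,\eta}$, sends $a\otimes x$ to
\[\xi_5^*V_{45}^*\Sigma_{45}\,\Delta(a)_{35}\eta_5\,x_4.\]
By \eqref{canc} we may replace $\Delta(a)_{35}\eta_5$ by $a_3\eta_5$, which gives $a\otimes(\id\otimes\omega_{\xi,\eta})(V^*\Sigma)\,x$. By regularity the final closed span is
\[[\,F\mapsto a\otimes k'(\mu\otimes\id)(F)k\,]=\FF(N,A\otimes\K).\qedhere\]
\end{proof}

\begin{theorem}\label{closable}
Let $V$ be a regular multiplicative unitary. Then $M_*^\sharp$ is norm dense in $M_*$ and $\hM_*^\sharp$ is norm dense in $\hM_*$. In particular the antipode is closable.
\end{theorem}
\begin{proof}
We first show that the subspace $\mathcal D=\{\theta\in N_*:j(\theta)^*\in j(N_*)\}$ is dense in $N_*$. Fix a non-zero $P_0\in\mathfrak I$. Then $Q_{P_0^\dagger}$ is a non-zero normal map, so there is $F_0\in A\otimes\K$ with $F_1=Q_{P_0^\dagger}(F_0)\neq0$. Let $\theta\in N_*$ satisfy $\theta(F_1)=1$. Such functionals span $N_*$, so it is enough to approximate $\theta$ by elements of $\mathcal D$.

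By Proposition \ref{ideal} there are $P_n\in\mathfrak I$ with $Q_{P_n}\to\theta(\,\cdot\,)F_0$. Put $G_n=P_nP_0^\dagger$. Since $\mathfrak I$ is an ideal, both $G_n$ and $G_n^\dagger=P_n^\dagger P_0$ belong to $\mathfrak I$. Moreover
\[Q_{G_n}=Q_{P_0^\dagger}Q_{P_n}\longrightarrow\theta(\,\cdot\,)F_1.\]
The preadjoints of $Q_{G_n}$ thus converge to an idempotent with range $\mathbb{C}\theta$. By Lemma \ref{riesz}(ii), for large $n$ there are scalars $z_n\ne0$ and functionals $\theta_n\to\theta$ with $\theta_n\circ Q_{G_n}=z_n\theta_n$. Then $G_n(j(\theta_n))=z_nj(\theta_n)$, and hence
\[G_n^\dagger\big(j(\theta_n)^*\big)=\bar z_n\,j(\theta_n)^*.\]
We apply Lemma \ref{riesz}(i) to $j:N_*\to\hA\otimes\K$, the map $G_n^\dagger$ and the preadjoint of $Q_{G_n^\dagger}$. It gives $j(\theta_n)^*\in j(N_*)$. Thus $\theta_n\in\mathcal D$, as required.

Now let $\theta\in\mathcal D$ and $j(\theta)^*=j(\theta')$. For a finite rank projection $k$ define $\theta^k\in M_*$ by $\theta^k(x)=\theta(\Delta(x)(1\otimes k))$. By \eqref{sliceU} we have $\Tr_2(j(\theta)k_2)=\rho(\theta^k)$. Hence $\rho(\theta^k)^*=\rho(\theta'^k)$ and $\theta^k\in M_*^\sharp$. As $k$ increases to $1$, $\theta^k$ converges in norm to $\theta\circ\Delta$. Every element of $M_*$ has the form $\theta\circ\Delta$ with $\theta\in N_*$, so $M_*^\sharp$ is dense. The statement about $\hM_*^\sharp$ is the same result for $\widehat V$.
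\end{proof}

\section{The unitary antipode}\label{uan}
By a closed involution we mean a closed, densely defined, injective antilinear operator $T$ with $T=T^{-1}$. Its adjoint is determined by $\langle\alpha',T\alpha\rangle=\langle\alpha,T^*\alpha'\rangle$. The phase in its polar decomposition is an involutive antiunitary. A closed real subspace $E$ of a Hilbert space is called standard if $E\cap iE=0$ and $E+iE$ is dense. It defines the closed involution $\alpha+i\beta\mapsto\alpha-i\beta$, where $\alpha,\beta\in E$.

\begin{lemma}\label{invol}
The algebra $\hM$ has a faithful normal representation on a Hilbert space carrying a closed involution $T$ such that $\rho(\bar\omega)T\subset T\rho(\omega)$ for all $\omega\in M_*$.
\end{lemma}
\begin{proof}
The set $\mathfrak r=\{\rho(\omega):\omega=\bar\omega\}$ is a real algebra, and $\mathfrak r+i\mathfrak r$ is dense in $\hA$. We have $\nu(\rho(\omega))=\omega(\lambda(\bar\nu)^*)$. So $\nu\in\hM_*$ is real on $\mathfrak r$ whenever $\lambda(\bar\nu)$ is self-adjoint. By Theorem \ref{closable} such functionals span a dense subspace of $\hM_*$.

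Take one of them and write $\nu=\omega_{\eta,\xi}$ in a normal representation of $\hM$ with cyclic vector $\xi$. Let $E$ be the closure of $\mathfrak r\xi$. Then $E+iE$ is dense. The complex subspace $E_0=E\cap iE$ is invariant under $\mathfrak r$, hence under $\hM$. It follows that $E\cap E_0^\perp$ is an $\mathfrak r$-invariant standard subspace of $E_0^\perp$. The functional $\langle\eta,\cdot\,\rangle$ is real on $E$, so it vanishes on $E_0$. Thus $\nu$ is a coefficient of the representation on $E_0^\perp$.

The direct sum of these representations over all $\nu$ is faithful and contains an $\mathfrak r$-invariant standard subspace. We let $T$ be the associated involution.
\end{proof}

\begin{proposition}\label{R}
There are involutive $*$-anti-automorphisms $R$ of $M$ and $\widehat R$ of $\hM$ such that $R(A)=A$, $\widehat R(\hA)=\hA$, $(\widehat R\otimes R)(V)=V$ and
\[\Delta(R(x))=(R\otimes R)(\Sigma\Delta(x)\Sigma),\qquad x\in M.\]
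\end{proposition}
\begin{proof}
Represent $\hM$ as in Lemma \ref{invol}. The same lemma for $\widehat V$ gives a faithful normal representation of $M$ and a closed involution $\hT$ with $\lambda(\bar\nu)\hT\subset\hT\lambda(\nu)$. We let $V\in\hM\vt M$ act on the tensor product of the two spaces. For $\alpha,\alpha',\beta,\beta'$ in the domains of $T,T^*,\hT,\hT^*$ respectively we compute
\[\begin{split}
\langle\alpha'\otimes\beta',V(T\alpha\otimes\hT\beta)\rangle
&=\langle\alpha',\rho(\omega_{\beta',\hT\beta})T\alpha\rangle
=\langle\rho(\omega_{\hT\beta,\beta'})\alpha,T^*\alpha'\rangle\\
&=\langle\beta',\lambda(\omega_{\alpha,T^*\alpha'})\hT\beta\rangle
=\langle\lambda(\omega_{T^*\alpha',\alpha})\beta,\hT^*\beta'\rangle\\
&=\langle V^*(\alpha\otimes\beta),T^*\alpha'\otimes\hT^*\beta'\rangle.
\end{split}\]
Let $\mathbf T$ be the closed involution $T\otimes\hT$. The vectors $\alpha\otimes\beta$ and $\alpha'\otimes\beta'$ span cores for $\mathbf T$ and $\mathbf T^*$, so $V\mathbf T\subset\mathbf TV^*$. Taking inverses gives the opposite inclusion.

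Let $J$ and $\widehat J$ be the phases of $T$ and $\hT$. Comparing the polar decompositions of the two sides of $V\mathbf T=\mathbf TV^*$ we get
\[(J\otimes\widehat J)V^*(J\otimes\widehat J)=V.\]
Slicing this identity shows that $\widehat JA\widehat J=A$ and $J\hA J=\hA$. Put $R(x)=\widehat Jx^*\widehat J$ and $\widehat R(y)=Jy^*J$. Then $(\widehat R\otimes R)(V)=V$, and therefore
\[(\widehat R\otimes\Delta R)(V)=V_{12}V_{13}=(\widehat R\otimes R\otimes R)(V_{13}V_{12}).\]
Slicing the first leg gives the last assertion.
\end{proof}

Conjugation by $R$ preserves the completely bounded norm, and $a\,r_\omega(x)=R\big(\ell_{\omega\circ R}(R(x))R(a)\big)$. Lemma \ref{compact} thus has a counterpart for the other convolution:
\begin{equation}\label{rcomp}
[x\mapsto a\,r_\omega(x)]=\FF(M,A).
\end{equation}

\section{The Heisenberg algebra and the Haar weights}\label{haar}
\subsection{The Heisenberg algebra and its representations}
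Let $\HH=(\hM\vt M)_*$. The functionals $\nu\otimes\omega$ span a dense subspace of $\HH$. For $s\in\HH$ we define an element $\Pi(s)\in N=M\vt\B(H)$ and normal maps $t(s)$ on $M$ and $\widehat t(s)$ on $\hM$ by
\[\Pi(s)=s_{14}(V_{13}^*V_{12}^*V_{34}),\qquad t(s)x=s_{13}(V_{12}^*\Delta(x)_{23}),\qquad\widehat t(s)y=s_{23}(V_{13}^*\hD(y)_{12}).\]
The numbers $\|\Pi(s)\|$, $\|t(s)\|_{\cb}$ and $\|\widehat t(s)\|_{\cb}$ are at most $\|s\|$. For $s=\nu\otimes\omega$ we have
\[\Pi(s)=\Delta(\lambda(\nu))(1\otimes\rho(\omega)),\qquad t(s)x=\lambda(\nu)r_\omega(x),\qquad\widehat t(s)y=\rho(\bar\omega)^*\hr_\nu(y).\]
Lemma \ref{compact} and \eqref{rcomp} therefore give
\begin{equation}\label{tdense}
[t(\HH)]=\FF(M,A),\qquad[\widehat t(\HH)]=\FF(\hM,\hA).
\end{equation}
The map $\Pi$ is injective. Indeed, the slices of $V_{13}^*V_{12}^*V_{34}$ in the legs $2,3$ have closed span $[\xi_3^*V_{13}^*w_1V_{34}\eta_3]$, which is $\hA\otimes A$ by \eqref{regu}.

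We define a product on $\HH$ by
\[(ss')(z)=(s\otimes s')\big(V_{32}^*\,(\hD\otimes\Delta)(z)_{3124}\big),\qquad z\in\hM\vt M.\]
In terms of the maps $Y_\omega(z)=\omega_2(V_{12}^*(\id\otimes\Delta)(z))$ and $Y'_\nu(z)=\nu_1(V_{13}^*(\hD\otimes\id)(z))$ on $\hM\vt M$ this reads
\begin{equation}\label{prod}
(\nu\otimes\omega)s=s\circ Y_\omega\circ(\hr_\nu\otimes\id),\qquad s(\nu\otimes\omega)=s\circ Y'_\nu\circ(\id\otimes r_\omega).
\end{equation}
We have $\lambda(\nu)\lambda(\nu')=\lambda(\nu'\circ\hr_\nu)$. We also have the pentagon equation in the forms
\[V_{23}V_{12}^*=V_{13}^*V_{12}^*V_{23},\qquad(\id\otimes\Delta)(V)=V_{12}V_{13}.\]
These identities give
\begin{equation}\label{gens}
\begin{aligned}
\Pi(s\circ(\hr_\nu\otimes\id))&=\Delta(\lambda(\nu))\Pi(s),&\qquad t(s\circ(\hr_\nu\otimes\id))x&=\lambda(\nu)\,t(s)x,\\
\Pi(s\circ Y_\omega)&=(1\otimes\rho(\omega))\Pi(s),& t(s\circ Y_\omega)x&=r_\omega(t(s)x).
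\end{aligned}
\end{equation}
By \eqref{prod} and \eqref{gens} the maps $\Pi$ and $t$ are multiplicative. As $\Pi$ is injective, the product is associative and $\HH$ is a Banach algebra.

Let $\HH^\sharp$ be the subalgebra of those $s$ for which $\Pi(s)^*=\Pi(s^\sharp)$ for some $s^\sharp\in\HH$. For $\nu\in\hM_*^\sharp$ and $\omega\in M_*^\sharp$ we have
\[\Pi(\nu\otimes\omega)^*=(\nu^\sharp\otimes\omega^\sharp)_{14}(V_{34}V_{13}^*V_{12}^*)=(\nu^\sharp\otimes\omega^\sharp)_{14}(V_{14}^*\,V_{13}^*V_{12}^*V_{34})\in\Pi(\HH).\]
By Theorem \ref{closable}, $\HH^\sharp$ is dense in $\HH$. Hence $C=[\Pi(\HH)]=[\Delta(A)(1\otimes\hA)]$ is a $\mathrm{C}^*$-algebra. The algebras $\Delta(A)$ and $1\otimes\hA$ act on it non-degenerately as multipliers.

We shall also need the map $D:\HH\to\hA\otimes A$ given by
\[D(s)=(\id\otimes t(s))(V^*)=(\widehat t(s)\otimes\id)(V^*).\]
The two expressions agree, since for $s=\nu\otimes\omega$ both are equal to $(\rho(\bar\omega)^*\otimes\lambda(\nu))V^*$. This formula shows that $D$ has dense range. It also shows that
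\[\iota:(\hM\vt M)_*\to\HH^*=\hM\vt M,\qquad\iota(\theta)=\theta\circ D\]
sends the functional $(\nu\otimes\mu)(\,\cdot\,V)$ to $\rho(\bar\mu)^*\otimes\lambda(\nu)$. Thus $\iota$ is injective and its range is a dense subspace of $\hA\otimes A$.

\subsection{A positive eigenfunctional}
Fix a state $\kappa\in M_*$ and define $\delta:\HH\to\HH$ by $\delta(s)(z)=s(z(\rho(\kappa)^*\otimes1))$. On $\nu\otimes\omega$ it has the effect of replacing $\lambda(\nu)$ by $\ell_\kappa(\lambda(\nu))$. Therefore
\[\Pi(\delta(s))=(\ell_\kappa\otimes\id)(\Pi(s)),\qquad D(\delta(s))=\delta'(D(s)),\]
where $\delta'(z)=(\id\otimes\ell_\kappa)(zV)\,V^*$. For $p,q\in\HH$ we define operators on $\HH$ and on $\hM\vt M$ by
\[\Theta_{p,q}(s)=\delta(psq),\qquad\Theta'_{p,q}=\delta'\circ(\widehat t(q)\otimes t(p)).\]
The two expressions for $D$ give $D(psq)=(\widehat t(q)\otimes t(p))(D(s))$, so
\begin{equation}\label{inter}
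D\circ\Theta_{p,q}=\Theta'_{p,q}\circ D.
\end{equation}
The map $\Theta'_{p,q}$ is normal, and it is compact by \eqref{tdense}.

\begin{lemma}\label{Theta}
The adjoint $\Theta_{p,q}^*$ belongs to $\FF(\hM\vt M,\hA\otimes A)$. In particular $\Theta_{p,q}$ is compact.
\end{lemma}
\begin{proof}
We may assume that $p=\nu'\otimes\omega'$ and $q=\nu''\otimes\omega''$, where all four functionals have the form $\omega_{\xi,\eta}$. By \eqref{prod},
\[\Theta_{p,q}^*(z)=\big(Y'_{\nu''}\circ(\id\otimes r_{\omega''})\circ Y_{\omega'}\big)\big((\hr_{\nu'}\otimes\id)(z(\rho(\kappa)^*\otimes1))\big).\]
By Lemma \ref{compact} the innermost map lies in $[z\mapsto w\otimes(\nu\otimes\id)(z)]$. Next,
\[Y_{\omega_{\xi,\eta}}(w\otimes x)=(\xi_2^*V_{12}^*w_1)\Delta(x)_{23}\eta_2,\qquad
Y'_{\omega_{\xi,\eta}}(w\otimes x)=\xi_1^*V_{13}^*(\hD(w)_{12}\eta_1)x_3.\]
As maps of $x$, the first lies in $[x\mapsto w\otimes\ell_\omega(x)]$ by \eqref{regu}, and the second lies in $[x\mapsto w\otimes ax]$ by \eqref{canc}. Altogether
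\[\Theta_{p,q}^*\in\big[z\mapsto w\otimes a\,r_{\omega''}\big(\ell_\omega((\nu\otimes\id)(z))\big)\big],\]
and we conclude by \eqref{rcomp}.
\end{proof}

\begin{proposition}\label{state}
There are a non-zero positive functional $\chi$ on $C$ and $\theta\in(\hM\vt M)_*$ such that
\begin{equation}\label{chi}
\chi(\Pi(s))=\theta\big((\id\otimes t(s))(V^*)\big),\qquad s\in\HH.
\end{equation}
\end{proposition}
\begin{proof}
The map $\delta'$ is normal and fixes $V^*$. Hence there are $w\in\hA$, $a\in A$, $\nu\in\hM_*$ and $\mu\in M_*$ with $(\nu\otimes\mu)(\delta'(w\otimes a))=1$. By \eqref{tdense} we can choose $p,q\in\HH^\sharp$ so that $\Theta'_{p,q}$ is arbitrarily close to the rank one idempotent $z\mapsto(\nu\otimes\mu)(z)\,\delta'(w\otimes a)$. By Lemma \ref{riesz}(ii) we may assume that the preadjoint of $\Theta'_{p,q}$ has a non-zero eigenvalue. By \eqref{inter} and the injectivity of $\iota$, this is an eigenvalue of $\Theta_{p,q}^*$. It is then also an eigenvalue of the compact operator $\Theta_{p,q}$.

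Put $b_1=\Pi(p)^*$, $b_2=\Pi(q)$ and $\Phi_{ik}(F)=(\ell_\kappa\otimes\id)(b_i^*Fb_k)$ for $F\in N$. Since $\Phi_{12}\circ\Pi=\Pi\circ\Theta_{p,q}$ and $\Pi$ is injective, $\Phi_{12}$ has a non-zero eigenvalue. The map $(F_{ik})\mapsto(\Phi_{ik}(F_{ik}))$ on $2\times2$ matrices over $N$ is completely positive. This gives $\|\Phi_{12}^n\|^2\le\|\Phi_{11}^n\|\,\|\Phi_{22}^n\|$ for all $n$. Thus the completely positive map $\Phi=\Phi_{22}$ has spectral radius $r>0$.

There is a state $\chi$ on $N$ with $\chi\circ\Phi=r\chi$. We recall the argument. For $u>r$ the map $(u-\Phi)^{-1}$ is positive. The element $x_u=(u-\Phi)^{-1}(1)$ is positive and invertible, and
\[\Phi(x_u)=ux_u-1\le(u-\|x_u\|^{-1})x_u.\]
Hence $r\le u-\|x_u\|^{-1}$, so $\|x_u\|\to\infty$ as $u\downarrow r$. Choose states $\chi_u$ with $\chi_u(x_u)=\|x_u\|$. Any weak$^*$ cluster point $\chi$ of the states $\|x_u\|^{-1}\chi_u\circ(u-\Phi)^{-1}$ has the required property.

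The functional $\chi\circ\Pi\in\HH^*$ is non-zero, because its value at $\delta(q^\sharp q)$ is $\chi(\Phi(1))=r$. It is an eigenvector of $\Theta_{q^\sharp,q}^*$ for the eigenvalue $r$. By Lemma \ref{Theta} it lies in $\hA\otimes A$. By \eqref{inter} and Lemma \ref{riesz}(i) it is equal to $\iota(\theta)$ for some $\theta$.
\end{proof}

Let $\sigma$ be the GNS representation of $C$ associated with $\chi$, and let $\Omega$ be its cyclic vector. We write $\sigma(s)$ for $\sigma(\Pi(s))$. We now pass from \eqref{chi} to an equality between a single coefficient of $\sigma$ and a single coefficient of $t$.

\begin{proposition}\label{coef}
There are a vector $\zeta$, an element $f\in A$ and a non-zero $\mu_0\in M_*$ such that
\begin{equation}\label{key}
\langle\Omega,\sigma(s)\zeta\rangle=\mu_0(t(s)f),\qquad s\in\HH.
\end{equation}
\end{proposition}
\begin{proof}
Let $s,p\in\HH^\sharp$. By \eqref{chi},
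\[\langle\sigma(p)\Omega,\sigma(s^\sharp s)^n\sigma(p)\Omega\rangle\le\|\theta\|\,\|p^\sharp\|\,\|p\|\,\|t(s^\sharp s)\|_{\cb}^n\]
for all $n$. The vectors $\sigma(p)\Omega$ are dense, so the spectral theorem gives
\begin{equation}\label{bound}
\|\sigma(s)\|^2\le\|t(s^\sharp)\|_{\cb}\,\|t(s)\|_{\cb},\qquad s\in\HH^\sharp.
\end{equation}

Note that the resolvent of any $\Phi\in\FF(M,A)$ at a point $z\neq0$ is completely bounded. Indeed, write $\Phi=\Phi_0+\Phi_1$ with $\Phi_0$ of finite rank and $\|\Phi_1\|_{\cb}<|z|$. Then $(z-\Phi)^{-1}-(z-\Phi_1)^{-1}$ has finite rank. Hence the holomorphic functional calculus of $\Phi$ is continuous for $\|\cdot\|_{\cb}$.

By \eqref{tdense} and Lemma \ref{riesz}(ii) there is $p\in\HH^\sharp$ such that $t(p)$ has an eigenvalue $z_0\ne0$ whose Riesz projection $e$ has rank one. The union of the spectrum of $t(p)$ and the complex conjugate of the spectrum of $t(p^\sharp)$ has no accumulation point other than $0$. Cover this union and $0$ by the interiors of finitely many disjoint closed discs, so that $z_0$ is the only one of these points in its disc. By Runge's theorem there are polynomials $g_n$ with $g_n(0)=0$ which converge uniformly to $1$ on the disc of $z_0$ and to $0$ on the other discs. Put $p_n=g_n(p)\in\HH^\sharp$. Then $t(p_n)\to e$, and $t(p_n^\sharp)$ converges as well, both in $\|\cdot\|_{\cb}$. By \eqref{bound}, $\sigma(p_n)$ converges in norm to an operator $E$.

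Since $e\in\FF(M,A)$, we have $e=\mu(\,\cdot\,)f$ with $f\in A$, $\mu\in M_*$ and $\mu(f)=1$. For $s,q\in\HH$ we apply \eqref{chi} to $sp_nq$ and pass to the limit:
\[\langle\Omega,\sigma(s)E\sigma(q)\Omega\rangle=\theta(w_q\otimes t(s)f),\qquad w_q=\big(\id\otimes(\mu\circ t(q))\big)(V^*).\]
By \eqref{tdense} the functionals $\mu\circ t(q)$ are dense in $M_*$, so the elements $w_q$ are dense in $\hA$. As $\theta\neq0$, we can choose $q$ with $\mu_0=\theta(w_q\otimes\,\cdot\,)\ne0$. We put $\zeta=E\sigma(q)\Omega$.
\end{proof}

\subsection{Construction of the Haar weights}
Let $H_0=[\sigma(\HH)\zeta]$. Extending $\sigma$ to multipliers we obtain non-degenerate representations of $A$ and $\hA$ on $H_0$:
\[\pi(a)=\sigma(\Delta(a))|_{H_0},\qquad\widehat\pi(y)=\sigma(1\otimes y)|_{H_0}.\]
By \eqref{gens} and \eqref{key},
\[\langle\sigma(s)^*\Omega,\pi(a)\sigma(s')\zeta\rangle=\mu_0\big(t(s)(a\,t(s')f)\big)\]
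for $a\in\lambda(\hM_*)$, and hence for all $a\in A$. The right-hand side is normal in $a$. By density, every coefficient of $\pi$ extends to a normal functional on $M$. Thus $\pi$ extends to a normal representation of $M$.

\begin{proposition}\label{GNS}
There are a $\sigma$-weakly dense left ideal $\mathfrak n\subset M$ and an injective linear map $\Lambda:\mathfrak n\to H_0$ with dense range, whose graph is closed for the product of the $\sigma$-weak and weak topologies, such that $r_\omega(\mathfrak n)\subset\mathfrak n$ and
\begin{equation}\label{Lambda}
\Lambda(ax)=\pi(a)\Lambda(x),\qquad\Lambda(r_\omega(x))=\widehat\pi(\rho(\omega))\Lambda(x)
\end{equation}
for all $x\in\mathfrak n$, $a\in M$ and $\omega\in M_*$.
\end{proposition}
\begin{proof}
Let $\mathcal G\subset M\times H_0$ be the closure of $\{(t(s)f,\sigma(s)\zeta):s\in\HH\}$ in the stated topology. It is invariant under the pairs of maps $(t(s),\sigma(s))$. By \eqref{gens} it is invariant under $(r_\omega,\widehat\pi(\rho(\omega)))$ and under $(x,\xi)\mapsto(ax,\pi(a)\xi)$ for $a\in\lambda(\hM_*)$. The last property extends to all $a\in M$, since $\pi$ is normal.

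By \eqref{key} we have $\langle\Omega,\xi\rangle=\mu_0(x)$ for all $(x,\xi)\in\mathcal G$. If $(0,\xi)\in\mathcal G$, then $\langle\Omega,\sigma(s)\xi\rangle=0$ for all $s$, and so $\xi=0$. Thus $\mathcal G$ is the graph of a map $\Lambda$ with dense range which satisfies \eqref{Lambda}.

By \eqref{tdense}, every non-zero subspace of $M$ invariant under $t(\HH)$ is $\sigma$-weakly dense. This applies to the domain $\mathfrak n$ of $\Lambda$. The kernel of $\Lambda$ is invariant and $\sigma$-weakly closed, so it is $0$ or $M$. The second case would give $\mu_0=0$.
\end{proof}

Recall from \cite{KV2} that $(M,\Delta)$ is a \emph{locally compact quantum group} if $M$ has normal semifinite faithful weights $\varphi$ and $\psi$ such that
\[\varphi(\ell_\omega(x))=\omega(1)\varphi(x),\qquad\psi(r_\omega(x))=\omega(1)\psi(x)\]
for all $\omega\in M_*^+$ and all positive $x$ of finite weight. Its right regular representation is the unitary $V_\psi$ determined by $(\id\otimes\omega)(V_\psi)\Lambda_\psi(x)=\Lambda_\psi(r_\omega(x))$, where $\Lambda_\psi$ is the GNS map of $\psi$. The quantum group is called regular if $V_\psi$ is regular. We can now prove the main result.

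\begin{theorem}\label{main}
Let $V$ be a regular multiplicative unitary. Then $(M,\Delta)$ is a regular locally compact quantum group, and $A$ is its reduced $\mathrm{C}^*$-algebra. The map $\widehat\pi$ extends to a faithful normal representation of $\hM$, and $(\widehat\pi\otimes\pi)(V)$ is the right regular representation of $(M,\Delta)$.
\end{theorem}
\begin{proof}
For $x\in M_+$ put $\psi(x)=\|\Lambda(x^{1/2})\|^2$ if $x^{1/2}\in\mathfrak n$, and $\psi(x)=\infty$ otherwise. By the polar decomposition and \eqref{Lambda}, $\psi(x^*x)<\infty$ if and only if $x\in\mathfrak n$, and then $\psi(x^*x)=\|\Lambda(x)\|^2$.

Let $x,y\in M_+$ and $b=(x+y)^{1/2}$. Write $x^{1/2}=ub$ and $y^{1/2}=vb$, where $u,v\in M$ and $u^*u+v^*v$ is the support of $b$. Then $b=u^*x^{1/2}+v^*y^{1/2}$. So $b\in\mathfrak n$ if and only if $x^{1/2},y^{1/2}\in\mathfrak n$, and \eqref{Lambda} gives $\psi(x+y)=\psi(x)+\psi(y)$. Thus $\psi$ is a weight.

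Suppose that $x_i\uparrow x$ and $\sup_i\psi(x_i)<\infty$. Then $x_i^{1/2}\to x^{1/2}$ $\sigma$-weakly, and the vectors $\Lambda(x_i^{1/2})$ have a weak cluster point. The graph of $\Lambda$ is closed, so $\psi(x)\le\sup_i\psi(x_i)$. Hence $\psi$ is normal. It is semifinite because $\mathfrak n$ is dense, and faithful because $\Lambda$ is injective. The triple $(H_0,\pi,\Lambda)$ is its GNS construction.

Let $\eta\in H$ be a unit vector, let $(e_n)$ be an orthonormal basis of $H$ and put $\omega_n=\omega_{e_n,\eta}$. For $x\in\mathfrak n$ we have $r_{\omega_{\eta,\eta}}(x^*x)=\sum_nr_{\omega_n}(x)^*r_{\omega_n}(x)$. The operator $V'=(\widehat\pi\otimes\id)(V)$ is unitary, so \eqref{Lambda} gives
\[\psi\big(r_{\omega_{\eta,\eta}}(x^*x)\big)=\sum_n\|\widehat\pi(\rho(\omega_n))\Lambda(x)\|^2=\|V'(\Lambda(x)\otimes\eta)\|^2=\psi(x^*x).\]
Every element of $M_*^+$ is a sum of positive vector functionals, so $\psi$ is right invariant. By Proposition \ref{R}, $\varphi=\psi\circ R$ is left invariant. Thus $(M,\Delta)$ is a locally compact quantum group. By \eqref{Lambda}, $V'\in\B(H_0)\vt M$ is its right regular representation.

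Both $V'$ and $V\in\B(H)\vt M$ are unitary representations of $(M,\Delta)$. Their tensor product $V'_{13}V_{23}=V'^{*}_{12}V_{23}V'_{12}$ is equivalent to a multiple of $V$. It is also equivalent to a multiple of $V'$, because the regular representation of a locally compact quantum group absorbs every unitary representation from either side (Fell absorption, see \cite{SW2}). So $V$ and $V'$ are quasi-equivalent. This means that $\widehat\pi$ extends to a faithful normal representation of $\hM$. In particular the slices of $V'$ in the first leg have closed span $A$. Finally, applying $\widehat\pi\otimes\pi$ to $[(\hA\otimes1)V(1\otimes A)]=\hA\otimes A$ shows that $(\widehat\pi\otimes\pi)(V)$ is regular.
\end{proof}

A regular multiplicative unitary is \emph{biregular} \cite{BS} if also $[(\omega\otimes\id)(\Sigma V):\omega\in\B(H)_*]=\K$. A multiplicative unitary $W$ is \emph{modular} \cite{SW1} if there are positive injective self-adjoint operators $Q,\widehat Q$ and a unitary $\widetilde W$ such that $W$ commutes with $\widehat Q\otimes Q$ and
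\[\langle\xi\otimes\eta,W(\xi'\otimes\eta')\rangle=\langle\overline{\xi'}\otimes Q\eta,\widetilde W(\overline\xi\otimes Q^{-1}\eta')\rangle\]
whenever the right-hand side is defined. It is manageable if one can take $\widehat Q=Q$.

\begin{corollary}\label{modular}
Every regular multiplicative unitary $V$ is biregular, and its amplification to $H\otimes\ell^2$ is modular. In particular $(A,\Delta)$ is a quantum group in the sense of \cite{SW2}.
\end{corollary}
\begin{proof}
Applying $\widehat R\otimes R$ to \eqref{regu} gives $[(1\otimes A)V(\hA\otimes1)]=\hA\otimes A$. Hence $[(1\otimes H^*)V(H\otimes1)]=\K$, which is biregularity.

The regular representation of a locally compact quantum group is manageable \cite{KV1}. Two faithful normal representations on separable Hilbert spaces become unitarily equivalent after infinite amplification. So by Theorem \ref{main} the amplification of $V$ has the form $(u\otimes v)W(u\otimes v)^*$, with $u,v$ unitary and $W$ manageable with some operator $Q_0$. We take $\widehat Q=uQ_0u^*$ and $Q=vQ_0v^*$.
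\end{proof}

\begin{remark}
The multiplicative unitary of a Kac system is regular by definition, so Theorem \ref{main} provides Haar weights for all Kac systems. We do not claim that the unitaries $u$ and $v$ in the last proof can be taken equal. That is a question about strong regularity in the sense of \cite{Vaes}. There are locally compact quantum groups which are not regular, or not even semi-regular \cite{BSV}, and our method does not apply to non-regular multiplicative unitaries.
\end{remark}

\section{An application to braided quantum groups}\label{br}
Let $\Gamma$ be a second countable locally compact abelian group and $\Psi$ a continuous bicharacter on $\widehat\Gamma$. As in \cite{Kasp}, let $\tilde\Psi:\widehat\Gamma\to\Gamma$ be the homomorphism with $\langle\widehat\gamma',\tilde\Psi(\widehat\gamma)\rangle=\Psi(\widehat\gamma',\widehat\gamma)$.

For a strongly continuous unitary representation $w$ of $\Gamma$ and a spectral measure $h$ on $\Gamma$ commuting with it, we write $w(\pm h)=\int w(\pm\gamma)\,dh(\gamma)$. If $w$ and $h$ act on different tensor factors, then
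\begin{equation}\label{elem}
[(\K\otimes1)\,w_1(\pm h_2)\,(1\otimes\K)]=\K\otimes\K.
\end{equation}
Indeed, the functions $\gamma\mapsto f(\gamma)k\,w(\pm\gamma)$, with $f\in\mathrm{C}_0(\Gamma)$ and $k\in\K$, span a dense subspace of $\mathrm{C}_0(\Gamma,\K)$.

Let $u$ be a strongly continuous unitary representation of $\Gamma$ on a separable Hilbert space $L$. Let $d$ be the image under $\tilde\Psi$ of its spectral measure. Then $Z=u_1(d_2)$ is the image of $\Psi$ in $\B(L\otimes L)$, and $Z\Sigma$ is the braiding of $L$ with itself. The following definition specializes those of \cite{MRW,BR}.

\begin{definition}
A \emph{braided multiplicative unitary} is a unitary $F\in\B(L\otimes L)$ which commutes with all $u(\gamma)\otimes u(\gamma)$ and satisfies
\[F_{23}F_{12}=F_{12}\,Z_{23}F_{13}Z_{23}^*\,F_{23}.\]
It is \emph{regular} if $[(\K(L)\otimes1)Z^*F(1\otimes\K(L))]=\K(L)\otimes\K(L)$.
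\end{definition}

On $\mathrm{L}^2(\Gamma)$ consider the translations $(v(\gamma)\xi)(\gamma')=\xi(\gamma'+\gamma)$ and the spectral measure $g$ of the multiplication operators. We regard $u,d,v,g$ as acting on $H=L\otimes\mathrm{L}^2(\Gamma)$ and put $w(\gamma)=u(\gamma)v(\gamma)$. From now on leg numbers refer to copies of $H$. The \emph{bosonization} of $F$, introduced in \cite{MRW} as a semidirect product, is the unitary
\[V=PF'\in\B(H\otimes H),\qquad P=w_1(g_2),\qquad F'=v_2(d_2)\,F\,v_2(-d_2).\]

\begin{theorem}
The bosonization of a regular braided multiplicative unitary is a regular multiplicative unitary. Consequently it defines a locally compact quantum group.
\end{theorem}
\begin{proof}
The pentagon equation is due to \cite{MRW}, and we check it in our conventions. The unitary $P$ is multiplicative, $F'_{23}$ commutes with $P_{12}$, and $F'_{12}$ commutes with $P_{13}P_{23}$. Put $G=v_2(-d_1)v_3(d_3)$. By the $\Gamma$-invariance of $F$, the operator $F_{ik}$ commutes with $v_2(d_i)v_2(d_k)$. Moreover $P_{23}^*v_3(d_3)P_{23}=v_3(d_3)v_2(d_3)Z_{23}$. These two facts give
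\[F'_{12}=GF_{12}G^*,\qquad F'_{23}=GF_{23}G^*,\qquad P_{23}^*F'_{13}P_{23}=GZ_{23}F_{13}Z_{23}^*G^*.\]
Using the braided pentagon equation we obtain
\[V_{23}V_{12}=P_{23}P_{12}F'_{23}F'_{12}=P_{12}P_{13}P_{23}F'_{12}P_{23}^*F'_{13}P_{23}F'_{23}=V_{12}V_{13}V_{23}.\]

For regularity we use $Pv_2(d_2)=v_2(d_2)v_1(-d_2)Z^*P$ and $PF=u_2(-g_2)FPu_2(g_2)$. With the unitary $b=v(d)u(-g)$ on $H$ they give
\[V=(1\otimes b)\,v_1(-d_2)\,Z^*F\,P\,(1\otimes b^*).\]
Let $\K_L=\K(L)$ and $\K_\Gamma=\K(\mathrm{L}^2(\Gamma))$. The algebra $(\K_L)_1$ commutes with $v_1(-d_2)$, and $(\K_L)_2$ commutes with $P$. Using the regularity of $F$ and then \eqref{elem} twice, we get
\[\begin{split}
[\K(H)_1\,v_1(-d_2)Z^*FP\,\K(H)_2]&=[(\K_\Gamma)_1v_1(-d_2)(\K_L)_2\,(\K_L)_1P(\K_\Gamma)_2]\\
&=[(\K_L)_2\,\K(H)_1P(\K_\Gamma)_2]=\K(H)\otimes\K(H).
\end{split}\]
Hence $[(\K(H)\otimes1)V(1\otimes\K(H))]=\K(H)\otimes\K(H)$, so $V$ is regular and Theorem \ref{main} applies.
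\end{proof}

\end{document}
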